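# Sharp propagation of chaos for Coulomb gases, point vortices and distribution-dependent noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an entropy inequality, with a universal constant, that turns a global $L\log^2L$ bound on an exchangeable $N$-particle law into the sharp $k^2/N^2$ bound for its $k$-particle marginals, up to a one-particle term. We use it to obtain the rate $k^2/N^2$, uniformly in time and at every temperature, for the periodic Coulomb gas in dimensions two and three and for the two-dimensional viscous vortex model. For the Coulomb gas we prove a matching lower bound. We also obtain this rate for particles with spatial-distribution dependent noise, with no smallness assumption.

## 1. Introduction

Ren and Wang [1] estimate the relative entropy $H$ between diffusions with different coefficients. They deduce an entropy-cost inequality for McKean–Vlasov equations with distribution-dependent noise. They name mean-field particle systems as an application and the Coulomb interaction as the next case to treat. For the limit equation, that case was taken up in [2]. Here we treat the particle systems in both settings.

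Let $F_t$ be the law of $N$ exchangeable particles, $F_t^k$ its $k$-particle marginal, and $m_t$ the mean-field limit. A global bound $H(F_t|m_t^{\otimes N})\le C$ gives $H(F_t^k|m_t^{\otimes k})\le Ck/N$ by superadditivity. Lacker [3] discovered that, for additive noise and regular (for instance bounded) interactions, the true order is $k^2/N^2$; see also [4, 5]. To my knowledge, the best results in our settings are as follows.

* **Vortices.** The rate $k/N$ holds at every viscosity [6, 7]. S. Wang [8] proved the rate $k^2/N^2$ at high viscosity. At arbitrary viscosity he obtained $e^{Ck}/N^2$ for a short time. He left open whether the restriction can be lifted, and noted that he knew no example on the torus attaining $k^2/N^2$.
* **Coulomb and Riesz gases.** Following [9, 10], Z. Wang and Zhao [11] recently proved the global bound, hence the rate $k/N$, on finite time intervals for locally square-integrable potentials; see also [12]. The correlation estimates of [13] require a square-integrable *force*, which excludes the Coulomb and Biot–Savart kernels.
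* **Distribution-dependent noise.** Grass, Guillin and Poquet [14] proved the rate $k^2/N^2$ for diffusion matrices affine in the measure. They require the oscillation of the interacting part to be smaller than the ellipticity constant.

### New results

**Theorem A (global-to-local inequality).** *Let $m$ be a probability measure on any measurable space, and let $F=f\,m^{\otimes N}$ be an exchangeable probability measure. Put $M=\int f\log^2(e+f)\,dm^{\otimes N}$. There is a universal constant $C$ such that*
$$H(F^k|m^{\otimes k})\le C\,k\,H(F^1|m)+C\,M\,\frac{k^2}{N^2},\qquad 1\le k\le N.$$

The exponent $2$ of the logarithm cannot be replaced by any $\gamma\in(0,2)$. Take $m$ uniform on $\{\pm1\}$, $\varepsilon=N^{-\gamma}$ and $F=(1-\varepsilon)m^{\otimes N}+\frac\varepsilon2(\delta_{\mathbf 1}+\delta_{-\mathbf 1})$. Then $F^1=m$ and $\int f\log^\gamma(e+f)$ is bounded, but $H(F^k|m^{\otimes k})\ge c\varepsilon$ for $k=\lceil3\log_2N\rceil$ and large $N$.

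For the main application, let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, with
$$d\ge2,\qquad 0\le s\le d-2,\qquad s<d/2 .$$
Let $g$ be the periodic Riesz potential: $\hat g(0)=0$ and $\hat g(\xi)=|\xi|^{s-d}$ otherwise. Near $0$ it behaves like a positive multiple of $|x|^{-s}$, or of $-\log|x|$ if $s=0$. Let
$$K=-(\alpha I+J)\nabla g,$$
where $J$ is any antisymmetric matrix and $\alpha\ge0$, with $\alpha>0$ if $s>0$. Consider
$$dX^i_t=\frac1{N-1}\sum_{j\ne i}K(X_t^i-X_t^j)\,dt+\sqrt2\,dB_t^i,\qquad \partial_tm=\Delta m-\nabla\cdot(m\,K*m).\tag{1}$$
This includes the vortex model ($d=2$, $\alpha=0$) and the Coulomb gas ($d=2,3$, $s=d-2$, $J=0$). Since $\alpha$ and $J$ may be arbitrarily large, a time change covers every viscosity and temperature.

**Theorem B (singular interactions).** *Let $m_0$ be a smooth positive probability density and $F_0=m_0^{\otimes N}$. There is $C=C(d,s,\alpha,J,m_0)$ such that*
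$$\sup_{t\ge0}H(F_t^k|m_t^{\otimes k})\le C\,\frac{k^2}{N^2},\qquad N\ge2,\quad 1\le k\le N.$$
*If $\alpha>0$ and $m_0=1$, then for each $t>0$ there is $c_t>0$ such that $H(F_t^k|m_t^{\otimes k})\ge c_tk^2/N^2$ for all large $N$ and all $2\le k\le N$.*

For distribution-dependent noise, take $\kappa:\mathbb T^d\times\mathbb T^d\to\mathbb R^l$, write $\kappa\mu(x)=\int\kappa(x,y)\mu(dy)$, and let
$$a(t,x,\mu)=\mathsf a(t,x,\kappa\mu(x)),\qquad b(t,x,\mu)=\mathsf b(t,x,\kappa\mu(x)).$$
With $\mu^i=\frac1{N-1}\sum_{j\ne i}\delta_{X^j}$, consider
$$dX_t^i=b(t,X_t^i,\mu_t^i)\,dt+\sqrt{2a(t,X_t^i,\mu_t^i)}\,dB_t^i.\tag{2}$$

**Theorem C (distribution-dependent noise).** *Suppose that $\mathsf a,\mathsf b,\kappa$ are smooth, and that $a$ is symmetric with $a\ge\lambda I$ for some $\lambda>0$. Let $(m_t)_{t\le T}$ be a smooth positive solution of the associated McKean–Vlasov equation, and let $F_0=m_0^{\otimes N}$. Then*
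$$\sup_{t\le T}H(F_t^k|m_t^{\otimes k})\le C\,\frac{k^2}{N^2},\qquad 1\le k\le N,$$
*with $C$ independent of $N$ and $k$.*

### Method and credits

The smallness conditions in [8, 14] arise in closing a hierarchy of entropies and Fisher informations. Theorem A replaces that hierarchy by one global estimate and one single-particle estimate.

Theorem A is an entropic analogue, on arbitrary product spaces, of the level-2 inequality for Boolean functions [15]. Under an $L^2$ bound on $f$, such a result follows from orthogonality of the Hoeffding decomposition. Our dynamical estimates give much less integrability than $L^2$.

We also use the modulated Gibbs weight of [9], the $L^r$ hierarchy of [16], and linearized correlations as in [13]. As in the bi-coupling method [1], we pass through intermediate laws controlled by $L^p$ density bounds with $p$ near $1$.

## 2. Proof of Theorem A

In this section constants are universal, and integrals are taken against the appropriate power of $m$. A subscript $j$ on a density denotes its $j$-variable marginal. Put
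$$D(u|v)=u\log(u/v)-u+v,\qquad \ell(u)=\log(e+u).$$
We use the elementary inequalities
$$u\psi\le D(u|v)+v(e^\psi-1),\qquad \frac{(u-v)^2}{2(u+v)}\le D(u|v)\le\frac{(u-v)^2}v.\tag{3}$$
Since $D(u|v)=D(u|1)+u\log(1/v)+v-1$, they imply
$$D(u|v)\le 2D(u|1)+\frac{(v-1)^2}{v}\le2D(u|1)+6D(v|1)\qquad(v\ge\tfrac12).\tag{4}$$

**Lemma 1.** *Let $\xi_1,\dots,\xi_n$ be bounded, centered and i.i.d., with variance $\sigma^2>0$. Put $S=\sum\xi_j$ and $V=n\sigma^2+\sum\xi_j^2$. Then $\mathbb E[Ve^{S^2/(16V)}]\le Cn\sigma^2$.*

*Proof.* We use the method of mixtures [17]. The inequality $e^{x-x^2/2}\le1+x+x^2/2$ gives $\mathbb Ee^{\lambda S-\lambda^2V/2}\le1$ for all real $\lambda$. Let $v=n\sigma^2$ and average over $\lambda\sim N(0,1/v)$:
$$\mathbb E\Big[\sqrt{v/(v+V)}\;e^{S^2/(2(v+V))}\Big]\le1.$$
Since $v\le V$ and $\mathbb EV=2v$, Cauchy–Schwarz gives $\mathbb Ee^{S^2/(8V)}\le2$.

Let $S',V'$ be the same quantities for the $n-1$ variables other than $\xi_j$. Then $S^2/V\le2+2S'^2/V'$, with $0/0=0$. By independence, $\mathbb E[\xi_j^2e^{S^2/(16V)}]\le C\sigma^2$. Sum over $j$. ∎

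The next lemma says that passing to one coordinate divides relative entropy by $n$, up to a logarithmic weight. The reference density need not be a product.

**Lemma 2.** *Let $a,b$ be symmetric probability densities with respect to $m^{\otimes n}$, with $b\ge\frac12$. Put $\mathcal D_0=\int D(a|b)$ and $\mathcal D=\int D(a|b)\,\ell(a+b)$. Then*
$$n\int D(a_1|b_1)\le C\mathcal D+C\mathcal D_0\int b\,\ell(b).$$

*Proof.* Assume the right side is finite, and write $h=a+b$.

*Step 1.* We show that $\mathcal T:=\int(a_1-b_1)^2/h_1$ satisfies
$$n\mathcal T\le C\mathcal D.\tag{5}$$
Assume $\mathcal T>0$. Let $\xi$ be $(a_1-b_1)/h_1$ minus its $m$-mean. Then $\int\xi(a_1-b_1)=\mathcal T$. Since $h_1\ge\frac12$, we also have $\int\xi^2+\int\xi^2h_1\le C\mathcal T$. Form $S$ and $V$ from the variables $\xi(x_j)$. By Cauchy–Schwarz and (3),
$$(n\mathcal T)^2=\Big(\int(a-b)S\Big)^2\le2\mathcal D\int\frac{hS^2}{\ell(h)}.$$
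For $\tau\ge0$ we have $h\tau/\ell(h)\le32(h+e^{\tau/16})$, as one sees by distinguishing whether $\tau\le32\ell(h)$. Take $\tau=S^2/V$. By Lemma 1, the last integral is at most
$$32\int hV+32\int Ve^{S^2/(16V)}\le Cn\mathcal T.$$
This proves (5).

*Step 2: the case $\mathcal D_0\le1$.* Put
$$A=\{a_1>12b_1\},\quad \psi=1_A\log(a_1/b_1),\quad \Pi=\int a_1\psi,\quad Z=\sum_j1_A(x_j),\quad z=n\,m(A).$$
Here $\Pi<\infty$, because $\int D(a_1|b_1)\le\mathcal D_0$. On $A$ we have $a_1\ge6$. Hence
$$\int\psi\le\Pi/6,\qquad z\le n\int_Aa_1\le Cn\mathcal T\le C\mathcal D.$$

Split $n\Pi=\int a\sum_j\psi(x_j)$ according to the set $\Omega=\{Z\le2z+\ell(h)\}$. Outside $\Omega$ we have $a\le e^{Z-2z}$. By independence, this part is at most
$$e\,n\,e^{(e-1)z-2z}\int\psi\le\tfrac12n\Pi.$$
On $\Omega$ use $a\psi(x_j)\le1_A(x_j)\big[D(a|b)+be^{\psi(x_j)}\big]$, which follows from (3). This part is at most
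$$\int_\Omega ZD(a|b)+n\int_Aa_1\le\mathcal D+2z\mathcal D_0+C\mathcal D\le C\mathcal D.$$
Thus $n\Pi\le C\mathcal D$. Since $\int D(a_1|b_1)\le13\mathcal T+\Pi$, the lemma follows in this case.

*Step 3: the case $\mathcal D_0>1$.* By (4) and superadditivity of entropy,
$$n\int D(a_1|b_1)\le2\int a\log a+6\int b\log b.$$
By (3), $a\le D(a|b)+2b$. Hence $\int a\log a\le\mathcal D_0+\int a\,\ell(b)\le2\mathcal D+2\int b\,\ell(b)$. This suffices, because $\mathcal D_0>1$. ∎

**Proposition 3.** *In the setting of Theorem A, if $f\ge\frac12$ and $N\ge2$, then*
$$\int D(f_2|f_1\otimes f_1)\le CM/N^2.$$

*Proof.* Call the left side $\mathcal M$, and write $H_n=\int f_n\log f_n$. For $1\le n<N$ put $u=f_{n+1}(x,y)$, $\rho=f_1(x)$ and $b=f_n(y)$. For each $x$, apply Lemma 2 to $a=u/\rho$ and $b$. Multiply by $\rho$ and integrate in $x$.

We have $\int D(u|\rho b)=H_{n+1}-H_n-H_1$. By convexity, $\int b\,\ell(b)\le\int f\ell(f)\le\sqrt M$. Therefore
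$$n\mathcal M\le C\int D(u|\rho b)\,\ell(u/\rho+b)+C\sqrt M\,(H_{n+1}-H_n).\tag{6}$$

We claim that, pointwise,
$$D(u|\rho b)\,\ell(u/\rho+b)\le CD(u|b)\,\ell(u+b)+CD(\rho|1)\,b\,\ell(b).\tag{7}$$
By (4) and homogeneity, $D(u|\rho b)\le2D(u|b)+6bD(\rho|1)$. If $u\le4\rho b$, then $\ell(u/\rho+b)\le3\ell(b)$, and (7) follows. Otherwise $u/b\ge\max(2,\rho)$. Since $\rho\ge\frac12$, this gives $bD(\rho|1)\le D(u|b)$. As $\ell(u/\rho+b)\le2\ell(u+b)$, (7) holds again.

Let $\Phi(u)=u\log^2(8u)$. For $u,b\ge\frac12$,
$$\Phi(u)-\Phi(b)-\Phi'(b)(u-b)=2\log(8b)D(u|b)+u\log^2(u/b).$$
Since $D(u|b)\le u\log(u/b)$ when $u\ge b$, this is at least
$$D(u|b)\log\big(8\max(u,b)\big)\ge D(u|b)\,\ell(u+b).$$
The term $\Phi'(b)(u-b)$ integrates to zero in $x$. So (6) and (7) give
$$n\mathcal M\le C\Big(\int\Phi(f_{n+1})-\int\Phi(f_n)\Big)+C\sqrt M\,(H_1+H_{n+1}-H_n).$$
Sum over $n$, and use $\int\Phi(f)\le CM$ and $NH_1\le H_N\le\sqrt M$. We obtain $\binom N2\mathcal M\le CM$. ∎

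*Proof of Theorem A.* Suppose first that $f\ge\frac12$. If $2k\le N$, regard $\lfloor N/k\rfloor$ disjoint blocks of $k$ coordinates as new particles. Discarding the remaining coordinates does not increase $M$, since $u\ell(u)^2$ is convex. Proposition 3 gives
$$H_{2k}-2H_k\le CMk^2/N^2.$$
Divide by $2k$ and sum over powers of two. This gives $H_k\le kH_1+CMk^2/N^2$ when $k\le N$ is a power of two. Monotonicity of $H_k$ handles all other $k\le N/2$. For $k>N/2$, use $H_k\le H_N\le M$.

In general, apply this result to $f'=(1+f)/2$. By convexity, this at most doubles $M$ and does not increase $H_1$. Conclude with the elementary bound
$$D(u|1)\le C\,D\big(\tfrac{1+u}2\big|1\big),\qquad u\ge0.\tag{8}$$
∎

We shall also need the following consequence. Define
$$\chi(x,y)=f_2(x,y)-f_1(x)-f_1(y)+1,\qquad w=f_2+(1+f_1)\otimes(1+f_1).$$
Then $|\chi|\le w$, and, with no lower bound on $f$,
$$\int\chi^2/w\le CM/N^2.\tag{9}$$
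Indeed, $\chi/2=(f_2'-f_1'\otimes f_1')+(f_1'-1)\otimes(f_1'-1)$ and $w\ge f_2'+f_1'\otimes f_1'$. Proposition 3 and (3) control the first term. For the second, use $\int(f_1'-1)^2/f_1'\le6\int D(f_1'|1)\le C\sqrt M/N$.

## 3. An $L^p$ estimate with a decreasing exponent

From now on we identify measures on tori with their Lebesgue densities, and $n=N-1$. Constants do not depend on $N$ or $k$.

Let $\mathcal L$ be a smooth elliptic diffusion generator on a torus, with second-order part $\operatorname{tr}(\mathbf a\nabla^2)$. Let $F>0$ solve $\partial_tF=\mathcal L^*F$ and be continuous up to $t=0$. Let $G_t>0$ be smooth. Neither needs to have mass one. Given a continuous $\omega(t)>0$, define $p=p(t)\in(1,2]$ by
$$1-\frac1p=\frac12\exp\Big(-\int_0^t\omega\Big),$$
and put
$$h=\frac FG,\qquad R=\frac{\mathcal L^*G-\partial_tG}G,\qquad\mathcal I=\int h^{p-2}\langle\mathbf a\nabla h,\nabla h\rangle G.$$

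**Lemma 4.** *Suppose that at each time there is a function $Q$ with*
$$\int h^pRG\le\tfrac12\mathcal I+\omega\int h^pQG,\qquad\int e^QG\le C_0.$$
*Then*
$$\int h_t^{p(t)}G_t+\frac12\int_0^t(p-1)\mathcal I\le\int h_0^2G_0+C_0\int_0^t\omega.$$

*Proof.* At fixed $p$, the time derivative of $\int h^pG$ is
$$p\int h\,\mathcal L(h^{p-1})\,G-(p-1)\int\mathcal L(h^p)\,G+(p-1)\int h^pRG.$$
By the chain rule, the first two terms sum to $-p(p-1)\mathcal I$. Since $\dot p=-p(p-1)\omega$, we obtain
$$\frac d{dt}\int h^pG\le-\frac{p-1}2\mathcal I+(p-1)\omega\int h^p(Q-\log h^p)G.$$
Finally, $y(Q-\log y)\le e^Q$ for all $y>0$. ∎

## 4. Proof of Theorem C

Let $v=b-\operatorname{div}_xa$. After adjoining $\nabla_x\kappa$ to $\kappa$, the field $v$ is also a smooth function of $(t,x,\kappa\mu(x))$. Write $a_i,v_i$ for the coefficients at $(t,x_i,\mu^i)$, and $\bar a,\bar v$ for the coefficients with measure argument $m_t$. Then
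$$\mathcal L^*F=\sum_i\nabla_i\cdot(a_i\nabla_iF-v_iF).$$
Put
$$\zeta_i=\kappa(\mu^i-m_t)(x_i),\qquad A_i=a_i-\bar a(x_i),\qquad E_i=A_i\nabla\log m_t(x_i)-v_i+\bar v(x_i).$$
By Taylor's formula, there is a bounded matrix field $\Lambda$ such that
$$|A_i|+|E_i|\le C|\zeta_i|,\qquad|E_i-\Lambda(t,x_i)\zeta_i|\le C|\zeta_i|^2.$$
By Hoeffding's inequality there is $c_0>0$ such that, for each fixed $x_i$,
$$\int e^{c_0N|\zeta_i|^2}\,dm_t^{\otimes n}\le2.\tag{10}$$

**Global estimate.** Take $G=m_t^{\otimes N}$ and $f=F/G$. Then $RG=\sum_i\nabla_i\cdot(E_iG)$. Integration by parts and Young's inequality give
$$\int f^pRG\le\tfrac12\mathcal I+C\int f^p\sum_i|\zeta_i|^2G.$$
By (10) and Jensen's inequality, $Q=c_0\sum_i|\zeta_i|^2$ satisfies $\int e^QG\le2$. So Lemma 4 applies with a constant $\omega$. Since $p\ge p(T)>1$, this and Hölder's inequality give, on $[0,T]$,
$$M\le C,\qquad\int|\zeta_1|^4F\le C/N^2,\qquad\int_0^T\mathcal I\,dt\le C.\tag{11}$$

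**One particle.** Let $\rho=f_1$. Integrating out the other particles gives
$$\partial_t(\rho m)=\nabla\cdot\big(\bar a\nabla(\rho m)-\bar v\rho m+mj\big),\qquad j(x_1)=\int(A_1\nabla_1f+E_1f)\,dm^{\otimes n}.$$
Let $y(t)=\int D(\frac{1+\rho}2|1)\,dm$. Then
$$y'=-\int\frac{\langle\bar a\nabla\rho,\nabla\rho\rangle+j\cdot\nabla\rho}{2(1+\rho)}\,dm\le C\int\frac{|j|^2}{1+\rho}\,dm.$$
We split $j$ into three terms. In the next three estimates $x_1=x$ is fixed, and the other variables are integrated against $m$.

First, by Cauchy–Schwarz, Hölder, (10) and $\rho^{2-p}\le1+\rho$,
$$\Big|\int A_1\nabla_1f\Big|^2\le\int f^{2-p}|A_1|^2\int f^{p-2}|\nabla_1f|^2\le\frac{C(1+\rho)}N\int f^{p-2}|\nabla_1f|^2.$$
By exchangeability, this contributes at most $C\mathcal I/N^2$ to $y'$.

Second, $\int\zeta_1f=\int[\kappa(x,x')-\kappa m(x)]\,[\chi(x,x')+\rho(x')-1]\,m(dx')$. Since $\int w(x,\cdot)\le3(1+\rho(x))$,
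$$\Big|\int\zeta_1f\Big|^2\le C(1+\rho(x))\int\frac{\chi^2}w(x,\cdot)+C\|\rho-1\|_{L^1(m)}^2.$$
By (9) and Pinsker's inequality, this contributes at most $C/N^2+Cy$.

Third, the squared Taylor remainder is at most $C(\int|\zeta_1|^2f)^2\le C\rho\int|\zeta_1|^4f$. By (11), it contributes at most $C/N^2$.

Thus $y'\le Cy+C(1+\mathcal I)/N^2$ and $y(0)=0$. Gronwall's lemma, (11) and (8) give $H(F_t^1|m_t)\le C/N^2$. Theorem A concludes the proof. ∎

## 5. Proof of Theorem B

Since $s<d/2$, we can fix $\gamma\in(0,1)$ with $s+1-\gamma<d/2$. Then fix $r>d$ so large that, with $r'=r/(r-1)$ and $q=2r'$,
$$r'(s+1)<d,\qquad q(s+1-\gamma)<d,\qquad\vartheta:=\frac{1+\gamma}2+\frac d{4r}<1.\tag{12}$$
In particular $g\in L^2$ and $K\in L^{r'}$.

### 5.1 Regularization and the limit equation

Until §5.6 we replace $g$ by $e^{\eta\Delta}g$, where $0<\eta\le1$, and keep the notation $g,K,m,F$. **All constants are independent of $\eta$ and $t$.** We have $\hat g\ge0$ and
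$$\Delta g\le C,\qquad|\nabla g(x)|\le C|x|^{-s-1},\qquad|x||\nabla g(x)|\le C(1+\alpha|g(x)|).\tag{13}$$

For the first bound, note that before regularization $-\Delta g$ is a positive multiple either of $\delta_0-1$ or of the Riesz potential with exponent $s+2$. Both are bounded below. For the other two, write
$$g=c\int_0^\infty(\mathsf p_{\tau+\eta}-1)\,\tau^{(d-s)/2-1}d\tau,$$
where $\mathsf p$ is the heat kernel. Gaussian bounds give $|\nabla g|\le C(|x|+\sqrt\eta)^{-s-1}$ and, if $s>0$, $g\ge c(|x|+\sqrt\eta)^{-s}-C$.

Consequently $\operatorname{div}K=-\alpha\Delta g\ge-C$. Also, $\|g-e^{\tau\Delta}g\|_2$ and $\|K-e^{\tau\Delta}K\|_{r'}$ tend to $0$ as $\tau\to0$, uniformly in $\eta$.

For $u>0$ on $\mathbb T^{dk}$ with $\int u\le1$, we have
$$\int u^{r-2}|\nabla u|^2\ge c\,\|u\|_r^r\log\|u\|_r,\tag{14}$$
with $c$ independent of $k$. To see this, let $X=\int u^r$. The dimension-free logarithmic Sobolev inequality on the torus bounds the left side below by $c\int u^r\log(u^r/X)$. Jensen's inequality for $\log u^{1-r}$ under the density $u^r/X$ gives $\int u^r\log(u^r/X)\ge X\log X/(r-1)$.

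The following facts are standard; compare [7, 10].

**Lemma 5.** *We have $m_t\ge c$ and $\|m_t-1\|_{C^j}\le C_je^{-c_jt}$ for every $j$.*

*Proof.* Since $\hat g\ge0$, we have $\frac d{dt}\int m\log m\le-\int|\nabla m|^2/m$. The logarithmic Sobolev and Pinsker inequalities give $\|m_t-1\|_1\le Ce^{-ct}$.

From $\operatorname{div}K\ge-C$ and (14) we get $\frac d{dt}\log\|m\|_r\le C-c\log\|m\|_r$. So $\|m\|_r$ and $\|K*m\|_\infty$ are bounded. Duhamel's formula on time intervals of length at most one then bounds $m$ in $C^\beta$ for $\beta<1-d/r$. Since $\|m\,K*m\|_{C^\beta}\le C\|m\|_{C^\beta}^2$ for every $\beta$, each further application gains half a derivative. Interpolation with the $L^1$ decay gives the decay in $C^j$.

The maximum principle gives $m_t\ge e^{-Ct}\min m_0$. Together with the decay, this gives the lower bound. ∎

### 5.2 Exponential moments

For a symmetric kernel $W$, put $\bar W(x)=\int W(x,y)\,m_t(dy)$ and
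$$W^\circ(x,y)=W(x,y)-\bar W(x)-\bar W(y)+\int\bar W\,dm_t,\qquad U_t[W]=\frac1n\sum_{i<j}W^\circ(x_i,x_j).$$
We identify $g$ with the kernel $g(x-y)$. Estimates of the following type are due to [11, 12]. We give a short martingale proof, in the spirit of [18].

**Lemma 6.** *For each $\beta\ge0$ there are $\varepsilon,C>0$ such that $|W|\le\varepsilon(1+\beta|g|)$ implies*
$$\int e^{U_t[W]-\beta U_t[g]}\,dm_t^{\otimes N}\le C.$$

*Proof.* Expectations refer to $m_t^{\otimes N}$. First let $V$ be a bounded symmetric kernel with
$$V\ge-\tfrac18,\qquad\sup_x\|V(x,\cdot)\|_{L^2(m_t)}\le\tfrac18.\tag{15}$$
We claim that $\mathbb Ee^{-U_t[V]}\le\sqrt3$.

Put $S_j=\sum_{i<j}V^\circ(x_i,\cdot)\in L^2(m_t)$. Then $U_t[V]=\sum_{j=2}^NS_j(x_j)/n$ is a sum of martingale differences, each at least $-\frac12$. Since $e^{-y}\le1-y+y^2$ for $y\ge-1$, successive conditioning gives
$$\mathbb E\exp\Big(-2U_t[V]-\frac4{n^2}\sum_j\|S_j\|^2\Big)\le1.$$
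By Cauchy–Schwarz and Jensen, $(\mathbb Ee^{-U_t[V]})^2\le\max_j\mathbb Ee^{4\|S_j\|^2/n}$. Each $S_j$ is a sum of at most $n$ independent centered vectors of norm at most $\frac14$. Hoeffding's inequality in Hilbert space [19, Theorem 3.5] gives $\mathbb P(\|S_j\|>y)\le2e^{-8y^2/n}$. So the maximum is at most $3$, which proves the claim.

Now split $g=g_1+g_2$ with $g_2=e^{\tau\Delta}g$. Since $g_2$ is positive definite, $U_t[g_2]\ge-4\|g_2\|_\infty\ge-C_\tau$. By (13), $g_1\ge-C\tau$. For $\varepsilon\le1$, the kernel $V=\beta g_1-W$ therefore satisfies
$$V\ge-C\beta\tau-\varepsilon C_\tau,\qquad\|V(x,\cdot)\|_{L^2(m_t)}\le C\beta\|g_1\|_2+\varepsilon C_\tau.$$
Choosing first $\tau$ and then $\varepsilon$ small gives (15). ∎

### 5.3 The global estimate

Let $\mathcal H_t=U_t[g]$ and $G_t=e^{-\alpha\mathcal H_t}m_t^{\otimes N}$. Put $\mathbf u=K*m-\nabla\log m$, so that $\partial_tm+\nabla\cdot(m\mathbf u)=0$. The drift of particle $i$ is $b_i=K*m(x_i)-(\alpha I+J)\nabla_i\mathcal H$. Hence
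$$\nabla_iG-b_iG=G\,\big(J\nabla_i\mathcal H-\mathbf u(x_i)\big).$$
Taking the divergence and using the antisymmetry of $J$, we find
$$R=\alpha\Big(\partial_t+\sum_i\mathbf u(x_i)\cdot\nabla_i\Big)\mathcal H+\sum_i\nabla\log m(x_i)\cdot J\nabla_i\mathcal H.$$
The material derivative commutes with centering, because $\mathbf u$ transports $m$. Moreover, $\nabla\log m(x)\cdot J\nabla g(x-y)$ has zero $m$-mean in $x$. Therefore $R=U_t[W_t]$, where
$$W_t(x,y)=(\mathbf z(x)-\mathbf z(y))\cdot\nabla g(x-y),\qquad\mathbf z=\alpha\mathbf u-J\nabla\log m.$$
By Lemma 5 and (13), $|W_t|\le Ce^{-ct}(1+\alpha|g|)$. By Lemma 6, Lemma 4 applies with $\omega=C'e^{-ct}$ and $Q=R/\omega$, for $C'$ large. Since $\omega$ is integrable, $2\theta:=\inf_t(1-1/p(t))$ is positive.

The ratio $F_0/G_0=e^{\alpha\mathcal H_0}$ need not satisfy a uniform $L^p(G_0)$ bound for any $p>1$, so we truncate it. For $L\ge0$, let $F^L$ solve the forward equation with $F_0^L=\min(F_0,e^LG_0)$. Then $F_t^L\le F_t$, and the missing mass is at most
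$$\pi(L):=m_0^{\otimes N}(\alpha\mathcal H_0>L).$$
The terms of $\mathcal H_0$ are orthogonal in $L^2(m_0^{\otimes N})$, so $\int\mathcal H_0^2\,dm_0^{\otimes N}\le C\|g\|_2^2$. Thus
$$\pi(L)\le C/L^2,\qquad\int_0^\infty L\,\pi(L)\,dL\le C.\tag{16}$$
Apply Lemma 4 to $e^{-L}F^L$. Hölder's inequality, followed by Cauchy–Schwarz and Lemma 6 with $\beta=2\alpha$, gives for every Borel set $A$
$$F_t^L(A)\le Ce^LG_t(A)^{2\theta},\qquad G_t(A)\le C\,m_t^{\otimes N}(A)^{1/2}.\tag{17}$$

Suppose that $Y\ge0$ satisfies $G_t(Y>y)\le Ce^{-cy}$ for all $y\ge0$. Taking $L=c\theta y$ gives $F_t(Y>y)\le\pi(c\theta y)+Ce^{-c\theta y}$. Hence $\int Y^2F_t\le C$, by (16).

This applies to $Y=\log_+f$, where $f=F_t/m_t^{\otimes N}$, because $m_t^{\otimes N}(f>e^y)\le e^{-y}$. By Lemma 6 it also applies to $Y=|U_t[W]|$ whenever $|W|\le C(1+\alpha|g|)$. For such $W$ we have therefore proved
$$M=\int\ell(f)^2F_t\le C,\qquad\int|U_t[W]|^2F_t\le C.\tag{18}$$

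By Theorem A, it remains to show that
$$H(F_t^1|m_t)\le C/N^2.\tag{19}$$
By (18), we may assume that $N$ is large.

### 5.4 A killed system with marginals bounded in $L^r$

We kill the particle system when it concentrates. This removes very little mass, and it closes the $L^r$ hierarchy for all times.

Split $K=K_1+K_2$ with $K_2=e^{\tau\Delta}K$, where $\tau$ will be chosen below. Fix a constant $A_0\ge1+\|K\|_1\sup_t\|m_t\|_\infty$, independent of $\tau$. Put
$$\Lambda_i=\frac1n\sum_{j\ne i}|K_2(x_i-x_j)|,\qquad\Gamma=(r-1)\sum_i(\Lambda_i^2-A_0^2)_+.$$
Let $\tilde F$ solve
$$\partial_t\tilde F=\mathcal L^*\tilde F-\Gamma\tilde F,\qquad\tilde F_0=F_0^L.$$
It is symmetric and classical for $t>0$, and $0<\tilde F\le F^L\le F$. Let $u_k$ be its $k$-particle marginal.

**Lemma 7.** *There are $\tau,\Theta>0$, independent of $L$ and $N$, such that $\|u_k(t)\|_r\le\Theta^k$ for all $t\ge0$ and $k\le N$.*

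*Proof.* Write $dx'=dx_{k+1}\cdots dx_N$. Then
$$\partial_tu_k=\Delta u_k-\sum_{i\le k}\nabla_i\cdot\Big(\frac{u_k}n\sum_{j\le k,\,j\ne i}K(x_i-x_j)+P_i+P_i'\Big)-\int\Gamma\tilde F\,dx',$$
where
$$P_i=\frac1n\sum_{j>k}\int K_2(x_i-x_j)\tilde F\,dx',\qquad P_i'=\frac{N-k}n\int K_1(x_i-x_{k+1})\,u_{k+1}\,dx_{k+1}.$$
Put $y_k=\|u_k\|_r$ and $y_{N+1}=0$. By Cauchy–Schwarz and Hölder,
$$\sum_{i\le k}|P_i|^2\le kA_0^2u_k^2+\frac{u_k}{r-1}\int\Gamma\tilde F\,dx',\qquad\|P_i'\|_r\le\|K_1\|_{r'}\,y_{k+1}.\tag{20}$$

Test the equation with $u_k^{r-1}$. The interactions among the first $k$ particles contribute at most $Cky_k^r$, because $\operatorname{div}K\ge-C$. The remaining fluxes contribute at most
$$(r-1)\sum_{i\le k}\int u_k^{r-2}\Big(\tfrac12|\nabla_iu_k|^2+|P_i|^2+|P_i'|^2\Big).$$
After inserting (20), the term containing $\Gamma$ cancels exactly against the killing term. Using (14), we get
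$$\frac d{dt}\log y_k\le-c\log y_k+Ck+Ck\,\|K_1\|_{r'}^2\Big(\frac{y_{k+1}}{y_k}\Big)^2,$$
with $c,C$ independent of $\tau$.

Choose $\Theta>\|m_0\|_\infty$ with $c\log\Theta>2C$. Then choose $\tau$ with $\|K_1\|_{r'}\le1/\Theta$. Initially $y_k<\Theta^k$ for all $k$. At a first time when some $y_k$ equals $\Theta^k$, its derivative would be negative, which is impossible. ∎

Fix this $\tau$. Hoeffding's inequality gives $m_t^{\otimes N}(\Gamma>0)\le Ne^{-c_1N}$, and $\Gamma\le CN$. Take $L=c_1\theta N/2$. By (17), $\int\Gamma\tilde F_t\le Ce^{-cN}$. With (16), this yields
$$\varepsilon_t:=\int(F_t-\tilde F_t)\le C/N^2\qquad(t\le N^2).\tag{21}$$
The one-particle killing term $\Gamma_1=\int\Gamma\tilde F\,dx_2\cdots dx_N$ satisfies $\|\Gamma_1\|_1\le Ce^{-cN}$ and $\|\Gamma_1\|_r\le CN$. Since $r>2$, interpolation gives
$$\|\Gamma_1\|_2\le Ce^{-cN}.\tag{22}$$

### 5.5 Proof of (19)

**Times $t\le N^2$.** Define $\tilde\chi,\tilde w$ from $\tilde F_t/m_t^{\otimes N}$ by the same formulas as $\chi,w$. The map $(\chi,w)\mapsto\chi^2/w$ is Lipschitz on the cone $|\chi|\le w$. So (9), (18) and (21) give
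$$\int\tilde\chi^2/\tilde w\;dm_t^{\otimes2}\le C/N^2+C\varepsilon_t\le C/N^2.$$
By Lemmas 5 and 7, $\|\tilde w\|_r\le C$. The exponent $q'$ conjugate to $q$ satisfies $1/q'=1/2+1/(2r)$. By Hölder's inequality, the symmetric function $\mathcal C=\tilde\chi\,m\otimes m$ therefore satisfies
$$\|\mathcal C\|_{q'}\le C/N.\tag{23}$$

Let $v=u_1-m$. Then $u_2=m\otimes m+v\otimes m+m\otimes v+\mathcal C$. With $\mathcal Av=\Delta v+\alpha\Delta g*v$, we have
$$\partial_tv=\mathcal Av-\nabla\cdot\big[v\,K*m+(m-1)K*v\big]-\nabla\cdot\!\int K(x-y)\,\mathcal C(x,y)\,dy-\Gamma_1.$$
Since $K*m=K*(m-1)$, Lemma 5 bounds the $L^2$ norm of the bracket by $Ce^{-ct}\|v\|_2$. Also $0\le-v_0\le m_0$, so $\|v_0\|_2^2\le C\varepsilon_0\le C/N^2$.

As $\hat g\ge0$, the self-adjoint operator $e^{\sigma\mathcal A}$ is $e^{\sigma\Delta}$ composed with an $L^2$ contraction. For $\|\varphi\|_2=1$, the function $\varphi_\sigma=e^{\sigma\mathcal A}\varphi$ thus satisfies
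$$\|\nabla\varphi_\sigma\|_2\le C\sigma^{-1/2}e^{-c\sigma},\qquad\|\nabla\varphi_\sigma(\cdot+z)-\nabla\varphi_\sigma\|_q\le C|z|^\gamma\sigma^{-\vartheta}e^{-c\sigma}.$$
The second bound interpolates the heat estimates $\|\nabla^j\varphi_\sigma\|_q\le C\sigma^{-j/2-d/(4r)}e^{-c\sigma}$ for $j=1,2$.

Since $K$ is odd and $\mathcal C$ is symmetric,
$$\begin{aligned}\Big|\iint\nabla\varphi_\sigma(x)\cdot K(x-y)\,\mathcal C\Big|&=\frac12\Big|\iint\big(\nabla\varphi_\sigma(x)-\nabla\varphi_\sigma(y)\big)\cdot K(x-y)\,\mathcal C\Big|\\&\le\frac CN\,\sigma^{-\vartheta}e^{-c\sigma}\Big(\int_{\mathbb T^d}|z|^{-q(s+1-\gamma)}dz\Big)^{1/q},\end{aligned}$$
by (13) and (23). By (12), the last integral is finite and the bound is integrable in $\sigma$. Duhamel's formula and (22) now give
$$\|v_t\|_2\le\frac CN+C\int_0^t(t-\sigma)^{-1/2}e^{-c(t-\sigma)}e^{-c\sigma}\|v_\sigma\|_2\,d\sigma.$$
By Hölder's inequality, $\|v_t\|_2^3\le CN^{-3}+C\int_0^te^{-3c\sigma}\|v_\sigma\|_2^3\,d\sigma$. Gronwall's lemma gives $\|v_t\|_2\le C/N$.

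We now restore the missing mass $\varepsilon=\varepsilon_t$. Write $F_t=\tilde F_t+\varepsilon P$, where $P$ is an exchangeable probability measure. Convexity and superadditivity give
$$H(F_t^1|m_t)\le H\Big(\frac{u_1}{1-\varepsilon}\Big|m_t\Big)+\frac\varepsilon NH(P|m_t^{\otimes N}).$$
By (3), the first term is at most $C(\|v_t\|_2^2+\varepsilon^2)$. Since $\varepsilon P\le F_t$, Cauchy–Schwarz bounds the second by
$$\frac1N\Big(\varepsilon\log\frac1\varepsilon+\sqrt{\varepsilon M}\Big).$$
By (18) and (21), both terms are $O(N^{-2})$.

**Times $t\ge N^2$.** Let $\bar B=N^{-1}\sum_iB^i$. The drift is translation invariant, so the processes $X^i-\sqrt2\bar B$ solve a closed system driven by $(B^i-\bar B)_i$. They are therefore independent of $\bar B$. Hence $F_t^1$ is the convolution of a probability measure with $\mathsf p_{t/N}$, and
$$\|F_t^1-1\|_\infty\le\|\mathsf p_{t/N}-1\|_\infty\le Ce^{-cN}.$$
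With Lemma 5, this proves (19) for these times too.

Theorem A, (18) and (19) give the upper bound of Theorem B, uniformly in $\eta$.

### 5.6 Removing the regularization

For the original potential, $\mathcal E=n^{-1}\sum_{i<j}g(x_i-x_j)$ is bounded below and tends to $+\infty$ at collisions. Away from collisions,
$$\mathcal L\mathcal E=\Delta\mathcal E-\alpha|\nabla\mathcal E|^2\le CN.$$
The initial positions are almost surely distinct. Itô's formula, stopped at large levels of $\mathcal E$, shows that no collision ever occurs. So (1) has a unique global strong solution.

The regularized kernels converge in $C^1_{\rm loc}(\mathbb T^d\setminus\{0\})$. With the same noise and initial data, the regularized particles therefore converge almost surely.

By Lemma 5 and compactness, the regularized densities converge to a smooth solution of the limit equation. That solution is unique by the $L^2$ energy estimate, since $K\in L^1$. Relative entropy is jointly lower semicontinuous, so the upper bound passes to the limit.

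### 5.7 The lower bound

Let $\alpha>0$ and $m_0=1$, so that $m_t=1$. Let $\xi=(1,0,\dots,0)$, and put
$$\phi(x)=e^{2\pi\mathrm i\,\xi\cdot x},\qquad S_k=\sum_{j\le k}\phi(X_t^j),\qquad V(t)=N^{-1}\mathbb E|S_N|^2.$$
Work first with the regularized system, and let $W(x,y)=(\nabla\phi(x)-\nabla\phi(y))\cdot K(x-y)$. Then $\bar W=-4\pi^2\alpha\hat g(\xi)\phi$. So the drift of $S_N$ is
$$-4\pi^2(1+\alpha\hat g(\xi))S_N+U_t[W].$$
By (13) and (18), applied to real and imaginary parts, $\mathbb E|U_t[W]|^2\le C$. Itô's formula gives
$$V'=8\pi^2\big[1-(1+\alpha\hat g(\xi))V\big]+O\big(\sqrt{V/N}\big),\qquad V(0)=1.$$
Thus for each $t>0$ there is $c\in(0,1)$ such that $V(t)\le1-c$ for all large $N$, uniformly in $\eta$. This bound passes to the singular system.

For $k\ge2$ put $Y=(|S_k|^2-k)/(2(k-1))$. By exchangeability,
$$\mathbb EY=\frac{k\,(V(t)-1)}{2(N-1)}\le-\frac{ck}{2N}.$$
Under Lebesgue measure, $Y$ is centered, $Y\ge-1$ and $\int Y^2\le1$. So $\log\int e^{-\lambda Y}\le\lambda^2$ for $0\le\lambda\le1$. The variational formula for entropy, with $\lambda=ck/(4N)$, yields
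$$H(F_t^k|m_t^{\otimes k})\ge\lambda\frac{ck}{2N}-\lambda^2=\frac{c^2k^2}{16N^2}.$$
This completes the proof of Theorem B. ∎

## References

1. P. Ren, F.-Y. Wang, *Bi-coupling method and applications*, arXiv:2302.13500.
2. X. Huang, P. Ren, F.-Y. Wang, *Entropy-cost inequalities for McKean–Vlasov SDEs with singular interactions*, arXiv:2505.19787.
3. D. Lacker, *Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions*, Probab. Math. Phys. 4 (2023).
4. D. Lacker, L. Le Flem, *Sharp uniform-in-time propagation of chaos*, arXiv:2205.12047.
5. M. Arnese, D. Lacker, *Sharp propagation of chaos for mean field Langevin dynamics, control, and games*, arXiv:2603.10988.
6. P.-E. Jabin, Z. Wang, *Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels*, Invent. Math. 214 (2018).
7. A. Guillin, P. Le Bris, P. Monmarché, *Uniform in time propagation of chaos for the 2D vortex model and other singular stochastic systems*, J. Eur. Math. Soc.
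8. S. Wang, *Sharp local propagation of chaos for mean field particles with $W^{-1,\infty}$ kernels*, arXiv:2403.13161.
9. D. Bresch, P.-E. Jabin, Z. Wang, *Mean field limit and quantitative estimates with singular attractive kernels*, Duke Math. J. 172 (2023).
10. A. Chodron de Courcel, M. Rosenzweig, S. Serfaty, *Sharp uniform-in-time mean-field convergence for singular periodic Riesz flows*, Ann. Inst. H. Poincaré C.
11. Z. Wang, X. Zhao, *Uniform partition-function estimates for Coulomb modulated energy at all positive temperatures*, arXiv:2609.00867.
12. M. G. Delgadino, R. Gvalani, M. Rosenzweig, *Sharp mean-field estimates for diffusive log/Riesz gases in the Hilbert–Schmidt regime*, arXiv:2609.02743.
13. M. Duerinckx, P.-E. Jabin, *Correlation estimates for Brownian particles with singular interactions*, arXiv:2510.01507.
14. J. Grass, A. Guillin, C. Poquet, *Sharp propagation of chaos for McKean–Vlasov equation with non constant diffusion coefficient*, arXiv:2410.20874.
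15. R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
16. D. Bresch, P.-E. Jabin, J. Soler, *A new approach to the mean-field limit of Vlasov–Fokker–Planck equations*, Anal. PDE.
17. V. de la Peña, M. Klass, T. L. Lai, *Self-normalized processes: exponential inequalities, moment bounds and iterated logarithm laws*, Ann. Probab. 32 (2004).
18. T. S. Lim, Y. Lu, J. Nolen, *Quantitative propagation of chaos in a bimolecular chemical reaction-diffusion model*, SIAM J. Math. Anal. 52 (2020).
19. I. Pinelis, *Optimum bounds for the distributions of martingales in Banach spaces*, Ann. Probab. 22 (1994).
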